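\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\DeclareMathOperator{\rate}{rate}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Lt}{\mathsf{L}}
\newcommand{\Rt}{\mathsf{R}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ques}[theorem]{Question}
\numberwithin{equation}{section}

\title[A sharp Birman--Series theorem]{A sharp Birman--Series theorem for geodesics with quadratically many self-intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a closed orientable hyperbolic surface. A typical geodesic arc of length $L$ on $S$ crosses itself about $\kappa_0L^2$ times, where $\kappa_0=1/(2\pi^2|\chi(S)|)$. We prove that the complete geodesics whose self-intersection numbers grow at most like $\kappa L^2$ cover a set of Hausdorff dimension exactly $\min\{2,\,1+2\sqrt{\kappa/\kappa_0}\}$. This set has zero area when $\kappa<\kappa_0/4$ and full area when $\kappa\ge\kappa_0/4$. We also show that geodesics obeying a uniform bound $\kappa L^2+C$ are nowhere dense for every $\kappa<\kappa_0/4$, while for $\kappa>\kappa_0/4$ the area they miss tends to zero as $C$ grows.
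\end{abstract}

\maketitle

\section{Introduction}

Let $(S,\rho)$ be a closed oriented hyperbolic surface, written as $\Gamma\backslash\HH$. A theorem of Birman and Series \cite{BS} says that the complete geodesics with a bounded number of self-intersections occupy very little of $S$: their union is nowhere dense and has Hausdorff dimension one. At the other extreme, almost every geodesic is dense, and its arcs of length $L$ have $(\kappa_0+o(1))L^2$ self-intersections (see Lalley \cite{Lalley}), where
\[
\kappa_0=\frac{1}{2\pi^2|\chi(S)|}~.
\]
In this paper we determine how the first behavior gives way to the second.

A \emph{crossing} of unit speed geodesic arcs $\alpha$ and $\beta$ is a pair of times $(s,t)$ at which $\alpha(s)=\beta(t)$ and the tangent vectors are not parallel. We write $i(\alpha,\beta)$ for the number of crossings, $k(\alpha)=\frac12 i(\alpha,\alpha)$ for the self-intersection number, and $\ell(\alpha)$ for the length. The \emph{rate} of a complete geodesic $\gamma$ is
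\[
\rate(\gamma)=\limsup_{T\to\infty}\frac{k(\gamma[-T,T])}{(2T)^2}~,
\]
which does not depend on the choice of $\gamma(0)$. We call $\gamma$ \emph{$(\kappa,C)$-bounded} if $k(\alpha)\le\kappa\,\ell(\alpha)^2+C$ for all of its subarcs $\alpha$. For $\kappa,C\ge0$ we consider the sets
\begin{align*}
\B(\kappa)&=\{p\in S: p\text{ lies on a geodesic of rate at most }\kappa\}~,\text{ and}\\
\B(\kappa,C)&=\{p\in S: p\text{ lies on a $(\kappa,C)$-bounded geodesic}\}~.
\end{align*}
The second set is compact, since crossings persist when arcs are slightly extended and perturbed.

Sets of this kind were introduced, in slightly different notation, by Sapir \cite{Sapir}. She extended the Birman--Series theorem to self-intersection growth $o(L^2)$. For growth $\kappa L^2$ she gave an upper bound on the dimension which tends to one as $\kappa\to0$, and proved nowhere density under a uniform bound with $\kappa$ sufficiently small. This left open the value of the dimension, and the rate at which sparseness ends. We find both. Throughout, $\dim$ is Hausdorff dimension. Theorems \ref{thm:upper}, \ref{thm:cantor} and \ref{thm:chords} below combine to give:

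\begin{cor}[Dimension formula]\label{cor:dim}
For every $\kappa\ge0$,
\[
\dim\B(\kappa)=\min\left\{2,\ 1+2\sqrt{\kappa/\kappa_0}\right\}~.
\]
\end{cor}

Although rates and dimensions are both measured with $\rho$, the answer depends only on the genus. The critical rate is one quarter of the typical one, and at that rate the area jumps from nothing to everything.

\begin{cor}[Threshold for area]\label{cor:area}
The set $\B(\kappa)$ has zero area if $\kappa<\kappa_0/4$, and full area if $\kappa\ge\kappa_0/4$. Moreover, for $\kappa_0/4<\kappa\le\kappa_0$,
\[
\dim\big(S\setminus\B(\kappa)\big)\le 3-2\sqrt{\kappa/\kappa_0}~.
\]
\end{cor}

\begin{cor}[Uniform bounds]\label{cor:uniform}
If $\kappa<\kappa_0/4$, then $\B(\kappa,C)$ is nowhere dense for every $C$, and its dimension tends to $1+2\sqrt{\kappa/\kappa_0}$ as $C\to\infty$. If $\kappa>\kappa_0/4$, then the area of $\B(\kappa,C)$ tends to the area of $S$ as $C\to\infty$.
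\end{cor}

\noindent We do not determine whether $\B(\kappa,C)$ acquires interior points as soon as $\kappa$ passes $\kappa_0/4$; see Question \ref{ques:interior}.

\subsection{Upper bounds on dimension}
As in \cite{BS,Sapir}, an upper bound on dimension comes from counting arcs with few self-intersections. Aougab and Souto \cite{AS} showed that the number of mapping class group orbits of curves with at most $k$ self-intersections is exponential in $\sqrt k$. More recently, Torkaman \cite{Torkaman} bounded the entropy of a geodesic current in terms of its self-intersection number, and Parlier \cite{Parlier} gave explicit bounds for the number of closed geodesics of bounded length and self-intersection. Locating the threshold requires the exact constant in the exponent, which we obtain in Lemma \ref{lem:count}. It leads to the following.

\begin{theorem}\label{thm:upper}
Fix $\kappa\ge0$ and $T_0>0$. Consider the complete geodesics $\gamma$ with $k(\gamma[-T,T])\le\kappa\,(2T)^2$ for all $T\ge T_0$. The set of their base points $\gamma(0)$ has upper box dimension at most $1+2\sqrt{\kappa/\kappa_0}$.
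\end{theorem}

To count arcs, we record how their strands merge in the triangles of a triangulation. This encodes a family of arcs by a list of integer partitions, whose total size is controlled by crossings. The encoding is wasteful for a single arc. The waste disappears when it is applied to many arcs at once, lifted at random to a large cover and oriented at random.

\subsection{Lower bounds on dimension and area}
Fix $o\in\HH$, and measure the length $|J|$ of an interval $J\subset\partial\HH$ by the angle it subtends at $o$. Put $r_M=2\pi/M$. A sequence $(\sigma_M)_{M\ge7}$ of probability measures on $\partial\HH$ is \emph{$h$-spread at $o$} if $\sigma_M$ gives mass $1/M$ to each interval of a partition of $\partial\HH$ into $M$ intervals of length $r_M$, and
\begin{equation}\label{eq:spread}
\sigma_M(J)\le A\,r_M\,\frac{(|J|/r_M)^h}{\log(e\,r_M/|J|)}\qquad\text{whenever }0<|J|\le r_M~,
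\end{equation}
with $A$ independent of $M$. A \emph{chord} of the sequence is a geodesic of $\HH$ with both endpoints in $\supp\sigma_M$, for some $M$.

\begin{theorem}\label{thm:cantor}
Let $o\in\HH$ and $0<h<1$.
\begin{enumerate}
\item There is a sequence, $h$-spread at $o$, whose chords project to geodesics of rate at most $h^2\kappa_0$.
\item For every $\kappa>h^2\kappa_0$ there is a sequence, $h$-spread at $o$, each of whose chords projects to a $(\kappa,C)$-bounded geodesic for some $C$.
\end{enumerate}
\end{theorem}

These chords are assembled from arcs that are typical for a second hyperbolic metric on $S$, chosen according to $h$. Typical geodesics are also the source of the lower bound in \cite{AS}.

It remains to measure the union of the chords. Ledrappier and Lindenstrauss \cite{LL} proved that projecting a flow-invariant measure from $T^1S$ to $S$ preserves its dimension when that is at most two, and gives an absolutely continuous measure otherwise. We use the same circle of ideas, which goes back to Marstrand and Kaufman \cite{Falconer,Kaufman}. The logarithm in \eqref{eq:spread} lets us include the critical case.

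\begin{theorem}\label{thm:chords}
Let $0<h<1$, and let $U\subset\HH$ be the union of the chords of a sequence that is $h$-spread at $o$.
\begin{enumerate}
\item If $h\le1/2$, then $\dim U\ge1+2h$.
\item If $h\ge1/2$, then $U$ has positive lower density at $o$.
\item If $h>1/2$, then $\dim(\HH\setminus U)\le3-2h$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Corollaries \ref{cor:dim}, \ref{cor:area} and \ref{cor:uniform}]
Let $\kappa'>\kappa$. The set $\B(\kappa,C)$ lies in one of the sets of Theorem \ref{thm:upper} for $\kappa'$, and $\B(\kappa)$ lies in a countable union of them. Letting $\kappa'\to\kappa$, we find that $1+2\sqrt{\kappa/\kappa_0}$ bounds both $\dim\B(\kappa)$ and the upper box dimension of $\B(\kappa,C)$. For $\kappa<\kappa_0/4$ this number is less than two, so $\B(\kappa)$ is null and $\B(\kappa,C)$ is nowhere dense.

Write $\B^*(\kappa)$ for the increasing union of the sets $\B(\kappa,C)$ over integers $C$; it is contained in $\B(\kappa)$. If $0<\kappa\le\kappa_0/4$, Theorems \ref{thm:cantor}(2) and \ref{thm:chords}(1) give $\dim\B^*(\kappa)\ge1+2h$ for all $0<h<\sqrt{\kappa/\kappa_0}$. If $\kappa=0$, a simple closed geodesic gives dimension one. This proves the claims about dimension below the threshold.

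Now take $h=1/2$. Since $o$ is arbitrary, Theorems \ref{thm:cantor} and \ref{thm:chords}(2) show that $\B(\kappa_0/4)$, and $\B^*(\kappa)$ for $\kappa>\kappa_0/4$, contain measurable sets of positive lower density at any given point of $S$. By the Lebesgue density theorem their complements are null. Finally, the bound on $\dim(S\setminus\B(\kappa))$ follows from Theorems \ref{thm:cantor}(1) and \ref{thm:chords}(3) as $h$ increases to $\sqrt{\kappa/\kappa_0}$.
\end{proof}

Section \ref{sec:ineq} collects estimates on intersection numbers, and Section \ref{sec:model} describes the encoding. Theorems \ref{thm:upper}, \ref{thm:cantor} and \ref{thm:chords} are proved in Sections \ref{sec:upper}, \ref{sec:cantor} and \ref{sec:chords}, and the paper ends with some questions.

\section{Inequalities for intersection numbers of arcs}\label{sec:ineq}

If $\tilde\alpha,\tilde\beta$ are lifts of $\alpha,\beta$, then $i(\alpha,\beta)$ is the number of $g\in\Gamma$ for which $\tilde\alpha$ meets $g\tilde\beta$ transversally. Cutting both arcs into pieces of length at most one gives
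\begin{equation}\label{eq:basic}
i(\alpha,\beta)\le C_\rho\,(\ell(\alpha)+1)(\ell(\beta)+1)~.
\end{equation}
Up to a linear error, intersection numbers are unaffected by moving endpoints or changing the metric.

\begin{lem}\label{lem:stable}
Let $\rho'$ be a hyperbolic metric on $S$, possibly equal to $\rho$, and let $D>0$. Let $\alpha,\beta$ be $\rho$-geodesic arcs and $\alpha',\beta'$ be $\rho'$-geodesic arcs. Suppose that $\alpha$ and $\alpha'$ have lifts whose corresponding endpoints are within distance $D$, and likewise for $\beta$ and $\beta'$. Then
\[
|i(\alpha,\beta)-i(\alpha',\beta')|\le C\,(\ell(\alpha)+\ell(\beta)+1)~,
\]
where $C$ depends only on $\rho$, $\rho'$ and $D$.
\end{lem}

\begin{proof}
By the Morse lemma there is $R\ge D$ such that $\tilde\alpha'$ lies in the $R$-neighborhood of $\tilde\alpha$. This neighborhood is convex, so it contains a homotopy from $\tilde\alpha$ to $\tilde\alpha'$ moving the endpoints by at most $D$. The same holds for $\tilde\beta$.

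For all but $O(\ell(\alpha)+\ell(\beta)+1)$ elements $g\in\Gamma$, neither of $\tilde\alpha$ and $g\tilde\beta$ has an endpoint within $2R$ of the other. For such $g$ the endpoints of each arc avoid the other arc throughout the homotopies, so the intersection number modulo two is preserved. Two geodesic segments, neither containing an endpoint of the other, are disjoint or cross exactly once. Hence $g$ contributes equally to $i(\alpha,\beta)$ and $i(\alpha',\beta')$.
\end{proof}

The next lemma is a version for arcs of Bonahon's continuity of the intersection form \cite{Bonahon}. Let $\lambda$ be the Liouville probability measure on $T^1S$.

\begin{lem}\label{lem:kernel}
For each $\eta>0$ there is a continuous function $K\ge0$ on $T^1S\times T^1S$, with $\iint K\,d\lambda\,d\lambda\le2\kappa_0$, such that all geodesic arcs $\alpha,\beta$ satisfy
\[
\left|\,i(\alpha,\beta)-\iint K(\dot\alpha(s),\dot\beta(t))\,ds\,dt\,\right|\le\eta\,\ell(\alpha)\ell(\beta)+C_\eta(\ell(\alpha)+\ell(\beta)+1)~.
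\]
\end{lem}

\begin{proof}
Let $r$ be a tenth of the systole and let $R=1/(4r\eta)$. Choose $\theta_0>0$ so that two geodesics of $\HH$ leaving a point at angle at most $\theta_0$ stay within distance $r$ for time $R$. Choose a continuous $\psi\ge0$ supported in $(-r,r)$ with integral one, and a continuous $c:[0,\pi/2]\to[0,1]$ vanishing near $0$ and equal to one on $[\theta_0,\pi/2]$. For $v,w\in T^1S$, the segments $\gamma_v[-r,r]$ and $\gamma_w[-r,r]$ have at most one crossing. If they have one, at times $(s,t)$ and with unoriented angle $\theta$, put $K(v,w)=\psi(s)\psi(t)c(\theta)$. Otherwise put $K(v,w)=0$. This function is continuous.

For fixed $v$, use the times $s,t$ and the oriented angle $\vartheta\in[0,2\pi)$ as coordinates for $w$. In these coordinates
\begin{equation}\label{eq:crofton}
d\lambda=\frac{|\sin\vartheta|\,ds\,dt\,d\vartheta}{4\pi^2|\chi(S)|}~,
\end{equation}
so $\int K(v,w)\,d\lambda(w)\le 1/(\pi^2|\chi(S)|)=2\kappa_0$.

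The double integral in the statement counts each crossing with weight $c(\theta)$, apart from crossings of the extended arcs within time $r$ of an endpoint. By \eqref{eq:basic} there are $O(\ell(\alpha)+\ell(\beta)+1)$ of those. It remains to bound the number of crossings $(s,t)$ of angle at most $\theta_0$. To each we attach the parallelogram
\[
\{(s+u,\ t\pm u+u'):|u|\le R,\ |u'|\le r\}~,
\]
of area $4Rr$, with the sign chosen so that the two crossing lifts are within $2r$ at all of these pairs of times. For a fixed lift of $\alpha$, a given pair of times can have this property for at most one lift of $\beta$, and two lifts cross at most once. So the parallelograms are disjoint. Their number is at most $(\ell(\alpha)+2R)(\ell(\beta)+2R+2r)/(4Rr)$, which gives the claim.
\end{proof}

\section{Combinatorial models for families of arcs}\label{sec:model}

Let $Z$ be a closed oriented hyperbolic surface and let $z\in Z$. Subdividing the Delaunay cells of $z$ by diagonals gives a geodesic triangulation of $Z$ whose only vertex is $z$. It has
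\[
F=2|\chi(Z)|+2
\]
triangles, and $3F$ co-oriented edges. In this section $\beta_1,\ldots,\beta_m$ are oriented geodesic arcs on $Z$, each contained in a complete geodesic that misses $z$.

\subsection{Itineraries and coherent crossings}
A \emph{passage} is an index $j$ together with an interior time at which $\beta_j$ crosses an edge. The \emph{itinerary} of $\beta_j$ is the sequence of co-oriented edges through which it passes. Between consecutive passages the arc leaves a triangle by the left or the right exit, and we record this \emph{turn} as $\Lt$ or $\Rt$. A co-oriented edge and the next turn determine the next co-oriented edge, and similarly in reverse.

We regard crossings within the family, including self-crossings, as unordered. Lift a crossing to a point $x\in\HH$ on two lifted arcs. Call it \emph{coherent} if some closed triangle containing $x$ has a side through which both lifts pass in the same direction.

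\begin{lem}\label{lem:half}
A coherent crossing of $\beta_j$ and $\beta_{j'}$, with $j\ne j'$, ceases to be coherent when one of the two arcs is reversed.
\end{lem}

\begin{proof}
If the lifts share two sides of a triangle, each enters by one and leaves by the other. So their directions agree on both sides or on neither. If $x$ lies in two triangles, it lies on their common side, and any passage of both lifts through a side of either triangle has the same relative direction as the lifts have across that common side. Thus all sides allowed in the definition give the same answer, and reversing one arc changes that answer.
\end{proof}

\subsection{Encoding by partitions}
We sort passages by their futures and record their immediate pasts. This device underlies the Lorenz braids of Birman and Williams \cite{BW}, whose description by Young diagrams is explained in \cite{Dehornoy}. It is also the basis of the Gessel--Reutenauer bijection \cite{GR} and the Burrows--Wheeler transform \cite{BuW}. We detect crossings by linked pairs, as in Cohen and Lustig \cite{CL}.

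\begin{lem}\label{lem:code}
Consider the families $(\beta_1,\ldots,\beta_m)$ with at most $P$ passages and at most $Q$ coherent crossings. The number of $m$-tuples of itineraries that occur is at most
\[
(P+1)^{6F}\,(3FP+1)^m\,\exp\left(\pi\sqrt{2F(Q+mP)}\right)~.
\]
\end{lem}

\begin{proof}
The \emph{future} of a passage of $\beta_j$ is the sequence of all later turns of $\beta_j$, followed by a terminal symbol $*_j$. Distinct passages have distinct futures. Order the passages through a co-oriented edge $e$ lexicographically by their futures, with
\[
\Lt<*_1<\cdots<*_m<\Rt~.
\]
Replace each passage in this list by the turn that precedes it, or by a symbol $\circ_j$ if it is the first passage of $\beta_j$. Call the resulting word $W_e$.

The words $W_e$ determine the itineraries. Indeed, suppose that a left turn leads from $e'$ to $e$. The passages through $e'$ followed by a left turn form an initial segment of the list for $e'$. Moving on to the next passage maps this segment, preserving order, onto the occurrences of $\Lt$ in $W_e$. The same holds for right turns and final segments. Hence the words tell us which passages have a successor and what that successor is. Starting from $\circ_j$, we read off the itinerary of $\beta_j$. If $\circ_j$ does not occur, the itinerary is empty.

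An \emph{inversion} is a pair of passages $p<p'$ through the same co-oriented edge, with $p$ preceded by $\Rt$ and $p'$ preceded by $\Lt$. We claim that there are at most $Q+mP$ inversions. Follow the two strands of an inversion forward for as long as their futures agree. This gives a run of common edges $e_1,\ldots,e_n$. The pair of passages through any $e_i$ determines the inversion, which is found by going backward until the preceding turns differ. In particular, there are at most $mP$ inversions for which the first difference of futures involves a terminal symbol, since then one of the passages through $e_n$ is the last passage of its arc.

For any other inversion, lift the two strands to $\HH$ through the same lift of $e_1$. In the triangle before $e_1$, the strand of $p$ comes from the right and that of $p'$ from the left. In the triangle after $e_n$, the strand of $p$ turns left and that of $p'$ turns right. If the strands were disjoint in these triangles and in those between them, the strand of $p$ would be on the right on $e_1$, hence on every $e_i$, and yet on the left on $e_n$. So they cross at a point $x$ of one of these triangles, and the crossing is coherent. Any side of a triangle containing $x$ through which both strands pass is one of the $e_i$. The crossing therefore determines the inversion, which proves the claim.

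Now we count the lists $(W_e)$. There are at most $(3FP+1)^m$ choices for the locations of the symbols $\circ_j$, and at most $(P+1)^{6F}$ choices for the numbers of letters $\Lt$ and $\Rt$ in the words. Given these, $W_e$ is determined by recording, for each $\Lt$, how many letters $\Rt$ precede it. These numbers form a partition of the number of inversions at $e$. For $t>0$, the generating function for the number $p(n)$ of partitions of $n$ satisfies
\[
\log\sum_{n\ge0}p(n)e^{-tn}=\sum_{j\ge1}\frac{1}{j(e^{tj}-1)}\le\frac{\pi^2}{6t}~.
\]
So the number of $3F$-tuples of partitions of total size at most $Q+mP$ is at most $\exp\big(t(Q+mP)+\pi^2F/(2t)\big)$. Optimizing $t$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:upper}}\label{sec:upper}

Fix $o\in\HH$. For $g\in\Gamma\setminus\{1\}$, let $\alpha_g$ be the projection to $S$ of the segment $[o,go]$. Let $N(L,\kappa)$ be the number of $g$ with $\ell(\alpha_g)\le L$ and $k(\alpha_g)\le\kappa L^2$.

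\begin{lem}\label{lem:count}
For every $\kappa\ge0$ we have $\displaystyle\limsup_{L\to\infty}\frac{\log N(L,\kappa)}{L}\le\sqrt{\kappa/\kappa_0}$.
\end{lem}

\begin{proof}
Fix $\eta>0$ and an integer $n\ge1$, and put $\kappa'=\kappa+3\eta$ and $m=n^2$. Implied constants may depend on everything except $L$.

We first pass to arcs that also cross each other rarely. Take $K$ from Lemma \ref{lem:kernel}, and partition $T^1S$ into Borel sets $V_1,\ldots,V_b$ so that $K$ varies by at most $\eta$ on each $V_i\times V_j$. Sort the arcs counted by $N(L,\kappa)$ according to the integer parts of the times they spend in the sets $V_i$. The largest class $G$ has at least $N(L,\kappa)/(L+1)^b$ members. For $\alpha,\beta\in G$, the integrals of $K$ along $\alpha\times\beta$ and along $\alpha\times\alpha$ differ by at most $2\eta L^2+O(L)$. Hence, for large $L$,
\begin{equation}\label{eq:pairs}
i(\alpha,\beta)\le i(\alpha,\alpha)+4\eta L^2+O(L)\le2\kappa'L^2\qquad(\alpha,\beta\in G)~.
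\end{equation}

Choose a connected cover $Z\to S$ of degree $n$. Choose $z\in Z$ off the images of the countably many geodesics through two points of $\Gamma o$, and triangulate as in Section \ref{sec:model}. Then $F=2n|\chi(S)|+2$.

Given $(\alpha_1,\ldots,\alpha_m)\in G^m$, choose one of the $n$ lifts of each $\alpha_j$ to $Z$ and one of its two orientations, uniformly and independently. For $j\ne j'$, a crossing of $\alpha_j$ and $\alpha_{j'}$ lifts to a crossing of the chosen lifts with probability $1/n$. By Lemma \ref{lem:half} it is then coherent with probability at most $1/2$. By \eqref{eq:pairs}, the expected number of coherent crossings is at most
\[
\binom m2\frac{2\kappa'L^2}{2n}+m\kappa'L^2\le\frac{m^2\kappa'L^2}{2n}\left(1+\frac2n\right)=:Q~.
\]
For each element of $G^m$, fix a choice with at most $Q$ coherent crossings. It has $O(L)$ passages, by \eqref{eq:basic} applied on $Z$.

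An itinerary arises from only boundedly many arcs $\alpha_g$. Indeed, a nonempty itinerary determines, up to the deck group of $Z$, the first and last triangles met by a lift to $\HH$, and each triangle contains boundedly many points of $\Gamma o$. An arc with empty itinerary has bounded length. Lemma \ref{lem:code} now gives
\[
m\log|G|\le\pi\sqrt{2F(Q+O(L))}+O(\log L)~,
\]
and therefore
\[
\limsup_{L\to\infty}\frac{\log N(L,\kappa)}{L}\le\pi\sqrt{\left(2|\chi(S)|+\frac2n\right)\left(1+\frac2n\right)\kappa'}~.
\]
As $n\to\infty$ and $\eta\to0$, the right side tends to $\pi\sqrt{2|\chi(S)|\kappa}=\sqrt{\kappa/\kappa_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $\Delta$ be the diameter of $S$, let $h>\sqrt{\kappa/\kappa_0}$, and let $T$ be large. Lift each geodesic $\gamma$ in the statement so that $d(o,\tilde\gamma(0))\le\Delta$. Choose $g_\pm\in\Gamma$ with $d(g_\pm o,\tilde\gamma(\pm T))\le\Delta$, and put $g=g_-^{-1}g_+$. Then $\ell(\alpha_g)\le2T+2\Delta$, and Lemma \ref{lem:stable} gives $k(\alpha_g)\le\kappa(2T)^2+O(T)$. By Lemma \ref{lem:count}, applied with a slightly larger $\kappa$, there are at most $e^{2hT}$ possibilities for $g$. The point $g_-^{-1}o$ lies within $2\Delta$ of $[o,go]$, so each $g$ comes from $O(T)$ pairs $(g_-,g_+)$.

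If two geodesics give the same pair, they are within $2\Delta$ of each other at times $\pm T$. The base point of one is then within $O(e^{-T})$ of the other geodesic. So the base points belonging to one pair lie in an $O(e^{-T})$-neighborhood of a segment of bounded length, which is covered by $O(e^T)$ balls of radius $e^{-T}$. In total $O(Te^{(1+2h)T})$ such balls suffice, and the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{thm:cantor}}\label{sec:cantor}

\subsection{Choosing a second metric}
Let $\rho'$ be another hyperbolic metric on $S$. The distances $d$ and $d'$ on the universal cover are bi-Lipschitz equivalent, so their circles at infinity are identified. For a $\rho'$-unit vector $v$, let $a_t(v)$ be the $d$-distance between the endpoints of a lift of the $\rho'$-geodesic arc of length $t$ starting at $v$. The geodesic flow $\phi_t$ of $\rho'$ is ergodic, so Kingman's theorem gives a constant $\Lambda(\rho')$ with $a_t(v)/t\to\Lambda(\rho')$ for almost every $v$. This is Thurston's length of a random geodesic \cite{Wolpert,Bonahon}. The following fact about it is standard, and we include the argument.

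\begin{lem}\label{lem:stretch}
For each $0<h<1$ there is a hyperbolic metric $\rho'$ with $\Lambda(\rho')=1/h$.
\end{lem}

\begin{proof}
We have $\Lambda(\rho)=1$. Any hyperbolic metric is joined to $\rho$ by a smooth path of hyperbolic metrics. Uniformly along such a path, the Morse lemma gives $a_{s+t}=a_s+a_t\circ\phi_s+O(1)$. Hence $\Lambda$ differs by $O(1/t)$ from the Liouville average of $a_t/t$. That average is continuous along the path, so $\Lambda$ is too.

It remains to see that $\Lambda$ is unbounded. Fix a simple closed $\rho$-geodesic $c$, whose lifts are at least some $w>0$ apart, and let $c'$ be the homotopic $\rho'$-geodesic. By \eqref{eq:crofton} and the ergodic theorem, a typical lifted $\rho'$-arc of length $t$ crosses $(2\kappa_0\ell_{\rho'}(c')+o(1))t$ lifts of $c'$. All but boundedly many of the corresponding lifts of $c$ separate its endpoints. Thus $\Lambda(\rho')\ge2\kappa_0w\,\ell_{\rho'}(c')$, and $\ell_{\rho'}(c')$ can be made as large as we like.
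\end{proof}

For $\xi\in\partial\HH$, let $x_\xi(t)$ be the unit speed $\rho$-ray from $o$ to $\xi$, and let $\gamma_\xi$ be its projection to $S$. If $\xi$ and $\xi'$ are at angle at most $e^{-t}$, then $d(x_\xi(t),x_{\xi'}(t))\le1$.

\begin{lem}\label{lem:blocks}
Let $0<h<1$. There are a family $\A$ of $\rho$-geodesic arcs, a number $T_*\ge1$, and a positive function $\epsilon(T)\to0$, such that the following hold for $T\ge T_*$.
\begin{enumerate}
\item If $\alpha,\beta\in\A$ have length at least $T$, then
\[
i(\alpha,\beta)\le(2h^2\kappa_0+\epsilon(T))\,\ell(\alpha)\ell(\beta)~.
\]
\item Every interval $I\subset\partial\HH$ of length $e^{-t}\le1$ contains at least $e^{(h-\epsilon(T))T}$ closed intervals of length $e^{-t-T}$, with disjoint interiors, such that $\gamma_\xi[t,t+T]\in\A$ for every $\xi$ in any of them.
\end{enumerate}
\end{lem}

\begin{proof}
We start with a distortion estimate. Given $I$ of length $e^{-t}\le1$ and midpoint $\xi_0$, choose $g_I\in\Gamma$ with $d(g_Io,x_{\xi_0}(t))\le\Delta$. For $\xi\in I$ we have $d(g_Io,x_\xi(t))\le\Delta+1$. The derivative of $g_I^{-1}$ at $\xi$ is the exponential of the Busemann difference between $o$ and $g_Io$, so it lies between $e^t/C_0$ and $C_0e^t$, where $C_0=e^{\Delta+1}$.

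Take $\rho'$ from Lemma \ref{lem:stretch}, and let $\nu$ be its visual probability measure at $o$. Put $t_\zeta(T)=d'(o,x_\zeta(T))$. By the Morse lemma, $x_\zeta(T)$ is at bounded distance from the point at time $t_\zeta(T)$ on the $\rho'$-ray from $o$ to $\zeta$. For $\nu$-almost every $\zeta$, that ray equidistributes for the Liouville measure of $\rho'$, and $a_t/t\to1/h$ along it. This is because both properties hold for almost every vector and depend only on the endpoint of the ray. The second property says that $t_\zeta(T)/T\to h$.

Since $\nu$ has full support, there is $c>0$ such that every interval of length $1/(3C_0)$ has $\nu$-measure at least $2c$. By Egorov's theorem, both convergences are uniform on a set $E$ with $\nu(E)\ge1-c$. Let $\A$ consist of the arcs $\alpha$ having a lift whose endpoints are within $\Delta+2$ of $o$ and $x_\zeta(\ell(\alpha))$, respectively, for some $\zeta\in E$.

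To prove (1), use Lemma \ref{lem:stable} to replace $\alpha$ and $\beta$ by initial arcs $\alpha',\beta'$ of $\rho'$-rays ending in $E$. Their $\rho'$-lengths are $(h+o(1))\ell(\alpha)$ and $(h+o(1))\ell(\beta)$. Lemma \ref{lem:kernel} for $\rho'$, together with uniform equidistribution, gives
\[
i(\alpha',\beta')\le(2\kappa_0+o(1))\,\ell_{\rho'}(\alpha')\,\ell_{\rho'}(\beta')
\]
uniformly as $T\to\infty$. This is (1).

For (2), let $\zeta\in E$. If $\zeta'$ is at $\rho$-angle at most $e^{-T}$ from $\zeta$, then the $\rho'$-rays to $\zeta$ and $\zeta'$ are at bounded distance at time $t_\zeta(T)$. So the set of such $\zeta'$ has $\nu$-measure $O(e^{-t_\zeta(T)})=e^{-(h+o(1))T}$, uniformly in $\zeta$. The image under $g_I^{-1}$ of the middle third of $I$ has length at least $1/(3C_0)$, so it meets $E$ in measure at least $c$. It therefore contains at least $e^{(h-o(1))T}$ points $\zeta_j\in E$ that are $C_0e^{-T}$-separated.

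By the distortion estimate the points $g_I\zeta_j$ are $e^{-t-T}$-separated. The intervals of length $e^{-t-T}$ centered at them lie in $I$ and have disjoint interiors. Let $\xi$ be in the $j$th interval. Then $x_\xi(t)$ is within $\Delta+1$ of $g_Io$. Also $x_\xi(t+T)$ is within $1$ of $x_{g_I\zeta_j}(t+T)$, which is within $\Delta+1$ of $g_Ix_{\zeta_j}(T)$, because the distance between asymptotic rays does not increase. Thus $\gamma_\xi[t,t+T]\in\A$.
\end{proof}

\subsection{Building the measures}
We alternate long arcs from $\A$ with short unconstrained arcs. The latter have a negligible effect on self-intersection, and they supply the logarithm in \eqref{eq:spread}.

\begin{proof}[Proof of Theorem \ref{thm:cantor}]
For $T\ge T_*$, let $q(T)$ be the least positive integer with $q(T)^{1-h}\ge e^{\epsilon(T)T+1}$, and put $\tau(T)=T+\log q(T)$. Then $\log q(T)=o(T)$, and
\begin{equation}\label{eq:children}
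q(T)\,e^{(h-\epsilon(T))T}\ge e^{h\tau(T)+1}~.
\end{equation}
For part (1) let $T_n=T_*+\sqrt n$. For part (2) let all $T_n$ equal one large constant, to be chosen below. In both cases $\tau_n:=\tau(T_n)=O(\sqrt n)$.

Fix $M\ge7$, and define $t_n$ by $e^{-t_0}=r_M$ and $t_n=t_{n-1}+\tau_n$. The intervals of generation zero are $M$ closed intervals of length $r_M$ covering $\partial\HH$. Given an interval of generation $n-1$, apply Lemma \ref{lem:blocks}(2) with $T=T_n$, and cut each resulting interval into $q(T_n)$ equal parts. These parts are its children. They have length $e^{-t_n}$, and by \eqref{eq:children} there are at least $e^{h\tau_n+1}$ of them. Give mass $1/M$ to each interval of generation zero, and divide the mass of each interval equally among its children. This defines $\sigma_M$.

If $e^{-t_{n+1}}<|J|\le e^{-t_n}$, then $J$ meets at most three intervals of generation $n$, so
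\[
\sigma_M(J)\le\frac3M\,e^{-h(t_n-t_0)-n}\le r_M\left(\frac{|J|}{r_M}\right)^he^{\tau_{n+1}-n}~.
\]
Also $\log(e\,r_M/|J|)\le1+t_{n+1}-t_0=O((n+1)^{3/2})$. Since $(n+1)^{3/2}e^{\tau_{n+1}-n}$ is bounded, \eqref{eq:spread} holds with a constant independent of $M$.

For $\xi\in\supp\sigma_M$ and $n\ge1$, the arc $\gamma_\xi[t_{n-1},t_n]$ consists of a member of $\A$ of length $T_n$, followed by an arc of length $\log q(T_n)$. A \emph{piece of generation $n$} is a geodesic arc of length $\tau_n$ with a lift whose endpoints are within distance one of $x_\xi(t_{n-1})$ and $x_\xi(t_n)$, for some such $\xi$. Combine Lemma \ref{lem:blocks}(1), Lemma \ref{lem:stable} and \eqref{eq:basic}. If $\alpha,\beta$ are pieces of generations $n,n'$ with $T_n,T_{n'}\ge T$, we get
\begin{equation}\label{eq:pieces}
i(\alpha,\beta)\le2\big(h^2\kappa_0+\epsilon'(T)\big)\,\ell(\alpha)\ell(\beta)~,
\end{equation}
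where $\epsilon'(T)\to0$ does not depend on $M$ or on the sequence $(T_n)$.

Let $\gamma$ be the projection of a chord. The two ends of the chord are asymptotic to rays from $o$ ending in $\supp\sigma_M$. So outside a compact subarc, each end of $\gamma$ is a concatenation of pieces of consecutive generations.

In part (1), fix $n_0$. The pieces of generation at least $n_0$ contained in $\gamma[-T,T]$ cover all but $o(T)$ of its length. Sum \eqref{eq:pieces} over ordered pairs of these pieces, and use \eqref{eq:basic} for the remainder. This gives $\rate(\gamma)\le h^2\kappa_0+\epsilon'(T_{n_0})$, and we let $n_0\to\infty$.

In part (2), choose the constant $T_1$ so that $\kappa_1:=h^2\kappa_0+\epsilon'(T_1)<\kappa$. Every subarc $\alpha$ of $\gamma$ consists of whole pieces and at most three further arcs, whose lengths are bounded in terms of $\gamma$. The same summation gives $k(\alpha)\le\kappa_1\ell(\alpha)^2+O(\ell(\alpha)+1)$, which is at most $\kappa\,\ell(\alpha)^2+C$ for a suitable $C$.
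\end{proof}

\section{Proof of Theorem \ref{thm:chords}}\label{sec:chords}

We work in the Klein model centered at $o$, where geodesics are Euclidean chords of the unit disc and $|J|$ is arc length. The Euclidean and hyperbolic metrics are locally bi-Lipschitz equivalent. On the square $|a|,|b|\le1/2$, the map sending $(a,b)$ to the left and right endpoints of the chord $y=ax+b$ is a smooth embedding in $\partial\HH\times\partial\HH$, and hence bi-Lipschitz.

Let $R>0$ be small, and choose $M$ with $r:=r_M\le R^2$. Let $\mu$ be the measure $\sigma_M\times\sigma_M$, written in the coordinates $(a,b)$ and restricted to
\[
|a|\le1/2~,\qquad|b|\le R/2~.
\]
The set
\[
U_R=\{(x,ax+b):|x|\le R,\ (a,b)\in\supp\mu\}
\]
is a compact subset of $U\cap[-R,R]^2$. The torus $\partial\HH\times\partial\HH$ is tiled by squares of side $r$, each of mass $(r/2\pi)^2$. Hence the total mass $\|\mu\|$ is comparable to $R$. Here and in the proof of (2), constants are independent of $R$ and $M$.

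\begin{proof}[Proof of Theorem \ref{thm:chords}]
(1) By \eqref{eq:spread}, a ball of radius $t$ has $\mu$-measure $O(t^{2h})$, so $\dim\supp\mu\ge2h$. We use two theorems of Marstrand \cite[Chapters 6 and 7]{Falconer}. First, almost every linear projection of a planar Borel set of dimension $s$ has dimension $\min\{s,1\}$. Second, a planar Borel set has dimension at least $1+s$ if its vertical slices have dimension at least $s$ over a set of positive length. The slice of $U_R$ over $x$ is the image of $\supp\mu$ under $(a,b)\mapsto ax+b$. So $\dim U_R\ge1+2h$.

(2) For $w=(a,b)$ and $w'=(a',b')$ in $\supp\mu$, put
\[
d_R(w,w')=\max\{|a-a'|,\ |b-b'|/R\}\le1~.
\]
A $d_R$-ball of radius $t$ is a rectangle with sides $2t$ and $2Rt$. By the tiling, by \eqref{eq:spread}, and because $h\ge1/2$, its $\mu$-measure is at most a constant times
\[
\begin{cases}
Rt^2 & \text{if } r/R\le t\le1~,\\
t^2 & \text{if } r\le t\le r/R~,\\
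rt/\log^2(er/t) & \text{if } t\le r~.
\end{cases}
\]
Summing over dyadic values of $t$ gives
\begin{equation}\label{eq:energy}
\iint\frac{d\mu(w)\,d\mu(w')}{d_R(w,w')}\le C\,\|\mu\|\left(R+\frac rR+r\right)\le C'R^2~.
\end{equation}

For $\delta>0$, the set of $x\in[-R,R]$ with $|(a-a')x+(b-b')|\le\delta$ has length at most $4\delta/d_R(w,w')$. Indeed, if $|b-b'|\le2R|a-a'|$, then $d_R\le2|a-a'|$, and the length is at most $2\delta/|a-a'|$. Otherwise $d_R=|b-b'|/R$, and the set is empty unless $\delta\ge|b-b'|/2$, in which case $2R\le4\delta/d_R$.

For $|x|\le R$ and $y\in\R$, define
\[
f_\delta(x,y)=\frac1\delta\,\mu\{(a,b):|ax+b-y|\le\delta/2\}~.
\]
Then $\iint f_\delta=2R\|\mu\|$, which is comparable to $R^2$. By the previous paragraph and \eqref{eq:energy},
\[
\iint f_\delta^2\le\frac1\delta\iint\frac{4\delta}{d_R(w,w')}\,d\mu(w)\,d\mu(w')\le4C'R^2~.
\]
By Cauchy--Schwarz, the support of $f_\delta$ has area at least $cR^2$, for some $c>0$ independent of $\delta$ and $R$. This support lies in the $\delta$-neighborhood of the compact set $U_R$. Letting $\delta\to0$, we see that $U\cap[-R,R]^2$ has area at least $cR^2$ for all small $R$.

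(3) We recall two facts. A compactly supported measure in dimension two has finite $s$-energy, for $0<s<2$, exactly when it lies in the Sobolev space $H^{(s-2)/2}$, and the energy bounds the square of the norm. Also, the Radon transform maps compactly supported elements of $H^{u}(\R^2)$ to $H^{u+1/2}$ of the space of lines, for $u\ge-1/2$ \cite[\S II.5]{Natterer}.

Suppose that $\dim(\HH\setminus U)>3-2h'$ for some $h'\in(1/2,h)$. The set $U$ is $\sigma$-compact, so Frostman's lemma gives a probability measure $\omega$ of finite $(3-2h')$-energy with compact support in $\HH\setminus U$. Then $\omega\in H^{1/2-h'}$. Regard its Radon transform $\Phi$ as a function of the two endpoints of a chord. It is nonnegative, not identically zero, and supported away from the diagonal, and it lies in $H^{1-h'}(\partial\HH\times\partial\HH)$. No chord of the sequence meets $\supp\omega$, so $\Phi$ and $\sigma_M\times\sigma_M$ have disjoint compact supports. Their pairing is therefore zero for every $M$.

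On the other hand, $\sigma_M(J)\le C|J|^h$ for all intervals $J$, uniformly in $M$. So the measures $\sigma_M\times\sigma_M$ have bounded $2h'$-energy, and are bounded in $H^{h'-1}$. They converge to the uniform measure as distributions, hence weakly in $H^{h'-1}$. It follows that $\Phi$ has integral zero, a contradiction. Letting $h'\to h$ gives (3).
\end{proof}

\subsection{Remarks and open questions}

\begin{rem}
For $0\le\kappa\le\kappa_0$, the unit vectors tangent to geodesics of rate at most $\kappa$ form a subset of $T^1S$ of dimension exactly $1+2\sqrt{\kappa/\kappa_0}$. The covering in the proof of Theorem \ref{thm:upper} works equally well for tangent vectors. For the lower bound, parametrize $T^1\HH$ by two endpoints and a time, and use the measure $\sigma_M\times\sigma_M\times dt$. The threshold $\kappa_0/4$ is the rate at which this dimension reaches two.
\end{rem}

\begin{rem}
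At every point of $S$, almost every direction defines a geodesic that equidistributes in both time directions. By Lemma \ref{lem:kernel} such a geodesic has rate at most $\kappa_0$. Thus $\B(\kappa_0)=S$, and the bound on the complement in Corollary \ref{cor:area} is not sharp at $\kappa=\kappa_0$.
\end{rem}

\begin{ques}\label{ques:interior}
Let $\kappa>\kappa_0/4$. Does $\B(\kappa,C)$ have nonempty interior for large $C$, and is $\B(\kappa)=S$? A point of $\HH$ lies on a geodesic with both endpoints in a Cantor set exactly when that set meets its image under the half-turn about the point. The question is therefore close to the problem of stable intersections of Cantor sets \cite{MY}.
\end{ques}

\begin{ques}
At the critical rate, for which functions $f(L)=o(L^2)$ do the geodesics whose subarcs of length $L$ have at most $\frac14\kappa_0L^2+f(L)$ self-intersections cover a set of positive area?
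\end{ques}

\end{document}
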